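\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pe}{\perp}
\newcommand{\pa}{\parallel}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
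\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1.}\ }

\title{Nonlinear layer potentials on uniformly rectifiable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a nonlinear version of the theorem of Coifman--McIntosh--Meyer and David. If $u$ solves the $p$-Laplace system, $1<p<\infty$, with a source $g$ carried by a uniformly rectifiable hypersurface, then the non-tangential maximal function of the flux $|\nabla u|^{p-2}\nabla u$ is controlled by $g$ in $L^q$. The exponent $q$ runs through the open range in which weak solutions exist. The estimate is uniform with respect to the gradient prescribed at infinity, and in this form it characterizes uniform rectifiability. We also bound solutions by the jump of their full Cauchy data, prove the analogue of Denjoy's conjecture for Lipschitz $p$-harmonic functions, and show that the Neumann and regularity problems for the $p$-Laplace equation are well-posed on Lipschitz domains. The proof rests on a quadratic estimate for a nonlinear first-order system.
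\end{abstract}

\maketitle

\section{Introduction}

\noindent This article concerns the $p$-Laplace system
\begin{equation}\label{PL}
 -\dv\big(|\nabla u|^{p-2}\nabla u\big)=g\sigma \qquad \text{in } \R^n,\quad n=1+d\geq 2,
\end{equation}
where $1<p<\infty$ and $u$ takes values in $\R^m$. Here $\sigma$ is the surface measure of a closed $d$-dimensional set $\Gamma$, and $g\in L^q(\sigma)$. The set $\Gamma$ may be a Lipschitz graph of any slope, or merely uniformly rectifiable. For $p=2$ the solution is the single layer potential of $g$.

Our aim is the non-tangential maximal estimate
\begin{equation}\label{goal}
 \big\|N_*\big(|\nabla u|^{p-2}\nabla u\big)\big\|_{L^q(\sigma)}\lesssim\|g\|_{L^q(\sigma)}.
\end{equation}
For $p=2$ it expresses the boundedness of the Riesz transform on $\Gamma$. This is due to Calder\'on \cite{Cal} and Coifman, McIntosh, and Meyer \cite{CMM} on Lipschitz graphs, and to David \cite{Dav} on uniformly rectifiable sets. We prove \eqref{goal} for every $p$. We also show that uniform rectifiability is necessary once a constant gradient is allowed at infinity, and we determine which rectifiable sets are removable for Lipschitz $p$-harmonic functions. Precise statements are given in Section~\ref{sec:main}.

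Estimates of this kind underlie the theory of elliptic boundary value problems with rough data. Our starting point was its treatment by Auscher and Egert \cite{AE}, which builds on \cite{AAM,AA}. There, a linear elliptic system is rewritten as a first-order system for the conormal gradient, and two facts are established. First, quadratic estimates show that the Hardy projections are bounded. In other words, every Cauchy datum is the jump between a solution above and a solution below the boundary, and it controls both of them. Second, for Hermitean coefficients a Rellich identity shows that either half of the Cauchy datum of a solution controls the other half. The scope of the linear theory keeps growing, see for instance \cite{BEH,BR,DU}. Its tools, however, are functional calculus, kernels, and duality, and none of them is available for \eqref{PL}. We shall see that both facts nevertheless survive.

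Nonlinear Calder\'on--Zygmund theory began with Iwaniec \cite{Iwa}. It is now known that in many respects the flux $|\nabla u|^{p-2}\nabla u$ depends on the data as if the equation were linear. It is dominated by the Riesz potential of order one of the total variation of the data \cite{DM,KM1,KM2}, it has almost one derivative in $L^1$ \cite{AKM}, and its mean oscillations obey the linear bounds \cite{DKS,BCDKS}. For \eqref{PL} with bounded $g$ and a $C^1$ interface, a $\mathrm{BMO}$ estimate is given in \cite{BPU}. These results stop short of \eqref{goal}. The Riesz potential of $|g|\sigma$ is infinite at almost every point where $g\neq0$, and neither $\mathrm{BMO}$ nor $W^{s,1}$, $s<1$, has traces on hypersurfaces. What is missing is cancellation between infinitely many scales, and this depends on the geometry of $\Gamma$.

The closest boundary estimates we know are those of Lewis and Nystr\"om \cite{LN}. They obtained non-tangential bounds and limits for the gradient of a \emph{positive} $p$-harmonic function that \emph{vanishes} on a portion of a Lipschitz boundary, using the boundary Harnack principle. We are not aware of an earlier estimate of the form \eqref{goal} on Lipschitz graphs for any $p\neq2$. It matters that our results concern the gradient: for the function itself, Wolff \cite{Wol} has shown that Fatou's theorem fails.

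The idea of the proof is as follows. Near a point where the gradient is much larger than the data, it changes little from one scale to the next, and it takes nearly the same values on the two sides of $\Gamma$. In particular, the system does not degenerate there. We have to prevent these small changes from accumulating.

In Section~\ref{sec:quadratic} we do so for two solutions, one above and one below a Lipschitz graph of small slope. We flatten the graphs by the Dahlberg--Kenig--Stein change of variables and test the first-order system with $(-\Delta_x)^{1/2}$. This operator is an average of second differences, so monotonicity produces a positive quadratic term without any linearization. The boundary terms from the two sides cancel up to the jump. Pull-backs and jump problems were used for the linear Cauchy integral by Dahlberg \cite{Dah} and Semmes \cite{Sem}. Translations and monotonicity were combined on Lipschitz domains by Savar\'e \cite{Sav}.

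In Section~\ref{sec:FS} we transfer this estimate to $\Gamma$ with the corona decomposition of David and Semmes \cite{DS}. The outcome is an inequality of Fefferman--Stein type \cite{FS}: the maximal function of a $p$-harmonic gradient is controlled by its oscillations across $\Gamma$. In Section~\ref{sec:layer} we bound these oscillations by the data, using the excess decay from \cite{BCDKS}. The converse is reduced, by linearization, to the theorem of Nazarov, Tolsa, and Volberg \cite{NTV}. Section~\ref{sec:removable} treats removable sets. In the linear case one passes from $L^q$ to $L^\infty$ estimates by the duality argument of Davie and {\O}ksendal \cite{DO}, and we replace it by a fixed point argument. Finally, Section~\ref{sec:wp} extends the theorem of Jerison and Kenig \cite{JK} on the Neumann and regularity problems to the $p$-Laplace equation. This one-sided result is more elementary and does not need Sections~\ref{sec:quadratic} and~\ref{sec:FS}.

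We do not treat measurable coefficients or lateral boundary conditions, so our theorems do not contain those of \cite{AE}. We also leave open whether purely unrectifiable sets of finite measure are removable for Lipschitz $p$-harmonic functions, which would be the nonlinear form of Vitushkin's conjecture.

\section{Notation and basic assumptions}

\subsection{General notation}
Points of $\R^n$ are written $X=(t,x)\in\R\times\R^d$, and $\partial_0=\partial_t$. A \emph{field} is a function $G$ with values in $\R^{m\times n}$. Its columns are grouped as $G_\pe=G_0$ and $G_\pa=(G_1,\dots,G_d)$. We put $\dv G=\sum_i\partial_iG_i$ and $\curl G=(\partial_iG_j-\partial_jG_i)_{i,j}$. For a ball $B\subseteq\R^n$ we write $\langle G\rangle_B$ for the mean value and
\[
 \|G\|_{s,B}:=\Big(\frac1{|B|}\int_B|G|^s\dd X\Big)^{1/s}.
\]
Let $a(\xi):=|\xi|^{p-2}\xi$. We shall use the standard relations
\begin{equation}\label{mono}
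\begin{aligned}
 (a(\xi)-a(\xi'))\cdot(\xi-\xi')&\simeq|a(\xi)-a(\xi')|\,|\xi-\xi'|,\\
 |a(\xi)-a(\xi')|&\simeq(|\xi|+|\xi-\xi'|)^{p-2}|\xi-\xi'|.
\end{aligned}
\end{equation}
The inverse of $a$ is the same map with $p'=p/(p-1)$ in place of $p$. Unless stated otherwise, implicit constants depend only on $n$, $m$, the exponents, and the geometric constants of $\Gamma$.

\subsection{Geometry of the boundary}

\begin{assumption}\label{ass}
The set $\Gamma\subseteq\R^n$ is closed and non-empty, and $\sigma:=\mathcal H^d|_\Gamma$ satisfies $\sigma(B(P,r))\simeq r^d$ for all $P\in\Gamma$ and $r>0$.
\end{assumption}

This is in force until the end of Section~\ref{sec:removable}. Let $\delta(X):=\dist(X,\Gamma)$. There is $c_0\in(0,\frac12]$ such that each ball $B(P,r)$ centered on $\Gamma$ contains a point with $\delta\geq c_0r$. The set $\Gamma$ also carries a system of \emph{dyadic cubes} \cite{Dav,HMM}, that is, a two-sided sequence of nested partitions. A cube $Q$ has a size $\ell(Q)\geq\diam Q$, which is halved from each generation to the next. After decreasing $c_0$, we can fix points $P_Q\in Q$ and $X_Q\in B(P_Q,\ell(Q))$ with
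\[
 \Gamma\cap B(P_Q,c_0\ell(Q))\subseteq Q,\qquad \delta(X_Q)\geq c_0\ell(Q).
\]
Cubes of different generations are regarded as different, and $Q\subseteq R$ means that $Q$ is $R$ or a descendant of $R$.

One calls $\Gamma$ \emph{uniformly rectifiable} if for every ball $B(P,r)$ centered on $\Gamma$, a fixed proportion of $\sigma(B(P,r))$ is covered by the image of a $d$-dimensional ball of radius $r$ under a map with a fixed Lipschitz bound. We shall only use the following consequence.

\begin{proposition}[Corona decomposition; {\cite{DS}, \cite[Lem.~2.2]{HMM}}]\label{prop:corona}
Let $\Gamma$ be uniformly rectifiable and $K\geq1$. The dyadic cubes can be split into \emph{bad} cubes and disjoint families, called \emph{trees}, with the following properties.
\begin{enumerate}
\item Each tree $\cS$ has a largest cube, its \emph{top}. If $Q\in\cS$, then all cubes between $Q$ and the top belong to $\cS$.
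\item For each cube $R$, the measures of all bad cubes and tops $Q\subseteq R$ add up to at most $C_K\sigma(R)$.
\item For each tree $\cS$ there is a rotated graph $\Gamma_\cS$ with Lipschitz constant at most $1/K$ such that $\dist(P,\Gamma_\cS)\leq\ell(Q)/K$ whenever $Q\in\cS$ and $P\in\Gamma\cap B(P_Q,K\ell(Q))$.
\end{enumerate}
\end{proposition}

\subsection{Maximal functions}
For $P\in\Gamma$, a field $G$, and a function $g$ on $\Gamma$ we put
\begin{gather*}
 N_*(G)(P):=\sup\big\{|G(X)|;\ X\notin\Gamma,\ c_0|X-P|\leq\delta(X)\big\},\\
 \cM_s(G)(P):=\sup_{r>0}\|G\|_{s,B(P,r)},\qquad
 M_sg(P):=\sup_{r>0}\Big(\frac1{r^d}\int_{B(P,r)}|g|^s\dd\sigma\Big)^{1/s}.
\end{gather*}
The operator $M_s$ is bounded on $L^q(\sigma)$ for $q>s$.

\begin{lemma}\label{lem:pot}
Let $s>1$ and $1\leq s_1<sn/d$. For a ball $B=B(P,r)$, $P\in\Gamma$, the function $I_Bg(X):=\int_B|X-Y|^{-d}|g(Y)|\dd\sigma(Y)$ satisfies
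\[
 \|I_Bg\|_{s_1,B}\lesssim\Big(\frac1{r^d}\int_B|g|^s\dd\sigma\Big)^{1/s}.
\]
\end{lemma}

\begin{proof}
We may assume $r=1$ and $s_1\geq s$. Choose $d/s<\gamma<n/s_1$. Since $(d-\gamma)s'<d$, H\"older's inequality gives $I_Bg(X)^s\lesssim\int_B|X-Y|^{-\gamma s}|g(Y)|^s\dd\sigma(Y)$ on $B$. As $\gamma s_1<n$, the claim follows from Minkowski's inequality in $L^{s_1/s}(B)$.
\end{proof}

If $\mathcal E$ is the fundamental solution of $-\Delta$, then $F=\nabla\mathcal E*(\mathbf 1_Bg\sigma)$ satisfies
\begin{equation}\label{F}
 -\dv F=g\sigma\quad\text{and}\quad|F|\lesssim I_Bg\qquad\text{in }B.
\end{equation}

\subsection{Weak solutions}
A field $G\in L^p_{\mathrm{loc}}(O)$ is \emph{$p$-harmonic} in an open set $O$ if $\curl G=0$ and $\dv a(G)=0$ there. Locally, $G$ is then the gradient of a $p$-harmonic map. Throughout, $\kappa:=\min\{2,p'\}$ and $e(W;B):=\|W-\langle W\rangle_B\|_{\kappa,B}$.

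\begin{proposition}[{\cite[Sec.~3]{BCDKS}}]\label{prop:excess}
There is $\vartheta\in(0,1)$, depending only on $n,m,p$, with the following property. If $u\in W^{1,p}(B)^m$ and $F\in L^{p'}(B)^{m\times n}$ satisfy $\dv a(\nabla u)=\dv F$ in a ball $B$, then
\[
 e(a(\nabla u);\vartheta B)\leq\tfrac12\,e(a(\nabla u);B)+C\|F\|_{p',B}.
\]
\end{proposition}

Taking $F=0$ and applying Campanato's criterion, we recover the interior estimates for a field $G$ that is $p$-harmonic in a ball $B$ of radius $r$. For some $\beta>0$ and all constant matrices $\zeta$,
\begin{align}
 \sup_{\frac12B}|a(G)-\zeta|+r^\beta[a(G)]_{C^\beta(\frac12B)}&\lesssim\|a(G)-\zeta\|_{\kappa,B},\label{int1}\\
 \sup_{\frac12B}|G|+r^\beta[G]_{C^\beta(\frac12B)}&\lesssim\|G\|_{p,B}.\label{int2}
\end{align}
By Schauder theory, $G$ is smooth where it does not vanish. If $G$ is $p$-harmonic off $\Gamma$, then $N_*(a(G)-\zeta)\lesssim\cM_\kappa(a(G)-\zeta)$ and $N_*(G)\lesssim\cM_p(G)$.

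Another consequence will be referred to as \emph{compactness}. Suppose the fields $G_j$ are bounded in $L^p_{\mathrm{loc}}(\R^n)$ and, near each compact set disjoint from $\Gamma$, are $p$-harmonic for large $j$. Then a subsequence converges locally uniformly off $\Gamma$ to some $G$. As $|\Gamma|=0$, we also have $G_j\rightharpoonup G$ in $L^p_{\mathrm{loc}}$ and $a(G_j)\rightharpoonup a(G)$ in $L^{p'}_{\mathrm{loc}}$.

\begin{definition}
Let $g\in L^1_{\mathrm{loc}}(\sigma)^m$ and $\xi\in\R^{m\times n}$. A \emph{potential of $g$ with gradient $\xi$ at infinity} is a distributional solution $u\in W^{1,p}_{\mathrm{loc}}(\R^n)^m$ of \eqref{PL} such that $\|a(\nabla u)-a(\xi)\|_{p',B(0,r)}\to0$ as $r\to\infty$.
\end{definition}

Let $\sG$ be the space of bounded, compactly supported $g$ with $\int g\dd\sigma=0$. Since $\sigma(\Gamma)=\infty$, it is dense in $L^q(\sigma)^m$ for $1<q<\infty$. For $g\in\sG$ the field $F_g:=\nabla\mathcal E*(g\sigma)$ decays like $|X|^{-n}$. By Lemma~\ref{lem:pot} it therefore belongs to $L^s(\R^n)$ for all $1<s<\infty$.

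\begin{lemma}\label{lem:exist}
Let $g\in\sG$, $\xi\in\R^{m\times n}$, and $\Psi(s):=(|a(\xi)|+s)^{p'-2}s^2$. There is a potential $u$ of $g$ with gradient $\xi$ at infinity such that
\begin{equation}\label{energy}
 \int_{\R^n}\Psi(|a(\nabla u)-a(\xi)|)\dd X\lesssim\int_{\R^n}\Psi(|F_g|)\dd X<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $u_j$ solve $\dv a(\nabla u_j)=\dv F_g$ in $B(0,j)$ with boundary values $\xi X$. Put $v_j=|a(\nabla u_j)-a(\xi)|$. The function $\omega(s)=\Psi(s)/s$ is increasing and doubling, and $|\nabla u_j-\xi|\simeq\omega(v_j)$ by \eqref{mono} for $p'$. Testing with $u_j-\xi X$ gives $\int\Psi(v_j)\leq C\int|F_g|\,\omega(v_j)$. The part where $2C|F_g|\leq v_j$ is absorbed on the left. Elsewhere the integrand is $\lesssim\Psi(|F_g|)$. Compactness and Fatou's lemma now yield a solution with \eqref{energy}. It is a potential because $s^{p'}\leq\eps+C_{\eps,\xi}\Psi(s)$ for every $\eps>0$.
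\end{proof}

\section{Main results}\label{sec:main}

\noindent Our principal result is the estimate for the single layer potential, together with its converse.

\begin{theorem}\label{thm:single}
Let $1<p<\infty$, let $\max\{1,p'd/n\}<q<\infty$, and let $\Gamma$ satisfy Assumption~\ref{ass}.
\begin{enumerate}
\item \emph{Boundedness}: Suppose that $\Gamma$ is uniformly rectifiable. For all $g\in L^q(\sigma)^m$ and $\xi\in\R^{m\times n}$ there is a potential of $g$ with gradient $\xi$ at infinity. Every such potential satisfies
\begin{equation}\label{main}
 \big\|N_*\big(|\nabla u|^{p-2}\nabla u-|\xi|^{p-2}\xi\big)\big\|_{L^q(\sigma)}\leq C\|g\|_{L^q(\sigma)},
\end{equation}
where $C$ depends only on $n,m,p,q$, and the geometric constants of $\Gamma$.
\item \emph{Necessity}: If \eqref{main} holds for all potentials, with $C$ independent of $g$ and $\xi$, then $\Gamma$ is uniformly rectifiable.
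\end{enumerate}
\end{theorem}

\begin{proof}
See Sections~\ref{sub:single} and~\ref{sub:converse}.
\end{proof}

The case $\xi=0$ is \eqref{goal}, whereas our proof of necessity uses $\xi\neq0$. Up to the endpoint, the range of $q$ is the one in which every $g\sigma$ belongs locally to the dual of $W^{1,p}$. It always contains $p'$, and it is all of $(1,\infty)$ if $p\geq n$.

The second result allows the tangential gradient to jump as well. We formulate it for the first-order system
\begin{equation}\label{FO}
 -\dv a(G)=g\sigma,\qquad \curl G=h\sigma.
\end{equation}
If $\Gamma$ is a Lipschitz graph, then $G$ consists of two $p$-harmonic gradients, one on each side. The function $g$ is the jump of their conormal derivatives and $h$ encodes the jump of their tangential parts. So the following is the nonlinear counterpart of the boundedness of the Hardy projections.

\begin{theorem}\label{thm:jump}
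Let $\Gamma$ satisfy Assumption~\ref{ass} and be uniformly rectifiable, and let $1<p\leq q<\infty$. Every solution $G\in L^p(\R^n)^{m\times n}$ of \eqref{FO} satisfies
\[
 \|N_*(G)\|_{L^q(\sigma)}\lesssim\big\||g|^{\frac1{p-1}}+|h|\big\|_{L^q(\sigma)}.
\]
\end{theorem}

\begin{proof}
See Section~\ref{sub:jump}.
\end{proof}

In the remaining two results $m=1$. A compact set $E$ is \emph{removable for Lipschitz $p$-harmonic functions} if every Lipschitz function on an open set $O\supseteq E$ that is $p$-harmonic in $O\setminus E$ is $p$-harmonic in $O$. For H\"older continuous functions with exponent less than one, the removable sets were characterized by Kilpel\"ainen and Zhong \cite{KZ}. In the Lipschitz case we obtain the analogue of Denjoy's conjecture. For $p=2$ see \cite{MP}.

\begin{theorem}\label{thm:denjoy}
Let $1<p<\infty$.
\begin{enumerate}
\item Let $\Gamma$ satisfy Assumption~\ref{ass} and be uniformly rectifiable, and let $E\subseteq\Gamma$ be compact. Then \eqref{PL} has a solution with $\|\nabla u\|_{L^\infty(\R^n)}\lesssim1$ for some $g$ with $|g|\leq\mathbf 1_E$ and $\int|g|\dd\sigma=\frac12\sigma(E)$.
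\item A compact, countably $d$-rectifiable set $E\subseteq\R^n$ is removable for Lipschitz $p$-harmonic functions if and only if $\mathcal H^d(E)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sec:removable}.
\end{proof}

Lastly, let $\Omega$ be a bounded Lipschitz domain with outer normal $\nu$ and tangential gradient $\nabla_T$. We define $N_*$ with $\Gamma=\partial\Omega$ and a sufficiently small $c_0$, using only points of $\Omega$.

\begin{theorem}\label{thm:wp}
Let $1<p<\infty$. For a $p$-harmonic function $u$ in $\Omega$ the following are equivalent.
\begin{enumerate}
\item $N_*(\nabla u)\in L^p(\partial\Omega)$.
\item $u\in W^{1,p}(\Omega)$ and its trace belongs to $W^{1,p}(\partial\Omega)$.
\item $u\in W^{1,p}(\Omega)$ and its weak conormal derivative is a function $g\in L^{p'}(\partial\Omega)$.
\end{enumerate}
In this case
\[
 \|N_*(\nabla u)\|_{L^p(\partial\Omega)}\simeq\inf_{c\in\R}\|u-c\|_{W^{1,p}(\partial\Omega)}\simeq\|g\|_{L^{p'}(\partial\Omega)}^{1/(p-1)}.
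\]
At almost every boundary point $\nabla u$ has a non-tangential limit $\xi$. The tangential part of $\xi$ is $\nabla_Tu$, and $a(\xi)\cdot\nu=g$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:wp}.
\end{proof}

Energy solutions exist and are unique. Hence, in the class (i), the regularity problem is well-posed for data in $W^{1,p}(\partial\Omega)$, and the Neumann problem is well-posed modulo constants for data in $L^{p'}(\partial\Omega)$ with mean zero.

\section{A quadratic estimate for the first-order system}\label{sec:quadratic}

\noindent The set $\Gamma$ plays no role in this section. Fix $0\leq\theta\in C_c^\infty(\{|y|<1\})$ with $\int\theta=1$, and put $\Av_tf(x):=\int_{\R^d}f(x+ty)\theta(y)\dd y$. Given a smooth $\varphi:\R^d\to\R$ with $\|\nabla\varphi\|_\infty\leq\eta\leq\frac14$, we define
\begin{equation}\label{Phi}
 \Phi(t,x):=(t+\Av_t\varphi(x),\,x).
\end{equation}
Its Jacobian matrix $J$ and the matrix $\cof J=(\det J)J^{-\top}$ satisfy $|J-I|+|\cof J-I|\lesssim\eta$ and $\frac34\leq\det J\leq\frac54$.

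Let $\R^n_\pm=\{\pm t>0\}$ and $\Lambda=(-\Delta_x)^{1/2}$. For a function $F$ on one of these half-spaces we write $F_t=F(t,\cdot)$ and
\[
 [F]:=F(t,x)-F(t,x'),\qquad \dd\mu:=\frac{\dd x\dd x'\dd t}{|x-x'|^{d+1}},\qquad F^*(x):=\sup_{|y-x|<|t|}|F(t,y)|.
\]
By Plancherel's theorem, there is $c_d>0$ such that
\begin{equation}\label{Pl}
 \int[F]\cdot[F']\dd\mu=c_d\int_{\R^n_\pm}F\cdot\Lambda F'\dd X.
\end{equation}

\begin{lemma}\label{lem:carleson}
For continuous $z$ on $\R^n_\pm$ we have $\int|z(t,x)|^2|[J]|^2\dd\mu\lesssim\eta^2\|z^*\|_{L^2(\R^d)}^2$.
\end{lemma}

\begin{proof}
The non-zero entries of $J-I$ have the form $k_f(t,x)=\int f(x+ty)\cdot\Theta(y)\dd y$, where $f=\nabla\varphi$ and $\Theta\in C_c^\infty(\{|y|<1\})^d$. For every $f\in L^2$, \eqref{Pl} gives
\[
 \int|[k_f]|^2\dd\mu\lesssim\iint|\omega|\,|\widehat\Theta(t\omega)|^2|\widehat f(\omega)|^2\dd t\dd\omega\lesssim\|f\|_2^2.
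\]
Let $B\subseteq\R^d$ be a ball of radius $r$, and split $\nabla\varphi=f_1+f_2$ with $f_1=\mathbf 1_{3B}\nabla\varphi$. For $|t|<r$ the function $k_{f_2}(t,\cdot)$ vanishes on $2B$, and it is bounded by $C\eta$. So the integral of $|[J]|^2\dd\mu$ over $\{|t|<r,\ x\in B\}$ is $\lesssim\eta^2r^d$. The claim follows from Carleson's embedding theorem.
\end{proof}

We write $\cC_r:=\{|t|\leq r,\ |x|\leq r\}$ and $\cC_r^\pm:=\cC_r\cap\{\pm t\geq0\}$. The following estimate is the core of the paper.

\begin{proposition}\label{prop:key}
There is $\eta\in(0,\frac14]$, depending only on $n,m,p$, with the following property. Let $\varphi^+,\varphi^-$ be smooth and $\eta$-Lipschitz, and let $\Phi^\pm$ be the corresponding maps \eqref{Phi}. Let $G$ be $p$-harmonic near $\Phi^+(\cC_4^+)\cup\Phi^-(\cC_4^-)$, let $|\xi|=1$, and put $Z^\pm:=G\circ\Phi^\pm-\xi$ on $\cC_4^\pm$. Suppose that for some $\eps>0$:
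\begin{enumerate}
\item[(a)] $|Z^\pm|\leq\frac12$ on $\cC_4^\pm$, and $|Z^\pm|\leq\eps$ on $\cC_4^\pm\setminus\cC_1$;
\item[(b)] $|Z^\pm(t,x)-Z^\pm(s,y)|\leq\eps$ for all points of $\cC_4^\pm$ with $\frac12|t|\leq|s|\leq|t|$ and $|x-y|\leq|t|$;
\item[(c)] $|Z^+(0,x)-Z^-(0,x)|\leq\eps$ for $|x|\leq4$.
\end{enumerate}
Then
\[
 \int_{|x|\leq1}\sup_{0<t\leq1}|Z^+(t,x)|^2\dd x\lesssim\eps^2.
\]
\end{proposition}

\begin{proof}
No constant in this proof depends on $\eta\leq\frac14$. We omit the superscript $\pm$ when arguing on one half-space. By \eqref{mono}, the map $b(z):=a(\xi+z)-a(\xi)$ satisfies $b(0)=0$ and
\begin{equation}\label{b}
 |b(z)-b(z')|\lesssim|z-z'|,\qquad(b(z)-b(z'))\cdot(z-z')\gtrsim|z-z'|^2\qquad(|z|,|z'|\leq\tfrac12).
\end{equation}

\step{Step 1: The first-order system}
Choose a smooth $0\leq\psi\leq1$ that equals $1$ on $\cC_1$ and is supported in the interior of $\cC_4$. Extend $Z$ by zero and put
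\[
 z:=\psi Z,\qquad w:=\psi\,b(Z),\qquad E:=zJ,\qquad H:=w\cof J.
\]
By (a), $G$ does not vanish on $\Phi^\pm(\cC_4^\pm)$. Hence these four fields are smooth up to $t=0$, and they have compact support. In $\cC_4^\pm$ we have $\curl(ZJ)=0$ by the chain rule and $\dv(b(Z)\cof J)=0$ by Piola's identity. Since $|Z|\leq\eps$ wherever $\psi\neq1$,
\begin{equation}\label{divcurl}
 |\dv H|+|\curl E|+|w-b(z)|\lesssim\eps\mathbf 1_{\cC_4}.
\end{equation}
In particular, the conormal gradient $f:=(H_\pe,E_\pa)$ and its companion $\tilde f:=(E_\pe,H_\pa)$ satisfy
\begin{equation}\label{evol}
 |\partial_tf+D\tilde f|\lesssim\eps\mathbf 1_{\cC_4},\qquad D:=\begin{bmatrix}0&\dv_x\\-\nabla_x&0\end{bmatrix}.
\end{equation}
This is the first-order formulation of \cite{AAM,AE}, except that $\tilde f$ now depends nonlinearly on $f$. We shall compare the finite quantities
\[
 \sN:=\sum_\pm\|(z^\pm)^*\|_{L^2(\R^d)},\qquad \sS^2:=\sum_\pm\int_{\R^n_\pm}|\Lambda^{1/2}E^\pm|^2+|\Lambda^{1/2}H^\pm|^2\dd X.
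\]
The $L^2$-norms of $E$ and $H$, both on the half-space and on $\{t=0\}$, are $\lesssim\sN$.

\step{Step 2: Monotonicity}
We claim that
\begin{equation}\label{wz}
 [w]\cdot[z]\geq c|[z]|^2-C\eps^2[\psi]^2,\qquad|[w]|\lesssim|[z]|+\eps|[\psi]|.
\end{equation}
By symmetry we may assume $\psi(t,x')\leq\psi(t,x)$. Then either $[\psi]=0$ or $|Z(t,x')|\leq\eps$. So $[z]$ and $[w]$ differ from $\psi(t,x)[Z]$ and $\psi(t,x)[b(Z)]$ by at most $C\eps|[\psi]|$, and \eqref{wz} follows from \eqref{b} and Young's inequality. Next,
\[
 [E]=[z]J(t,x')+z(t,x)[J],\qquad[H]=[w]\cof J(t,x')+w(t,x)[\cof J].
\]
The inner product of the two leading terms is $\det J(t,x')\,[w]\cdot[z]$. As $|w|\lesssim|z|$ and $|[\cof J]|\lesssim|[J]|$, another use of Young's inequality gives
\[
 [H]\cdot[E]\geq c\big(|[E]|^2+|[H]|^2\big)-C|z(t,x)|^2|[J]|^2-C\eps^2[\psi]^2.
\]
We integrate with respect to $\mu$. By \eqref{Pl} and Lemma~\ref{lem:carleson},
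\begin{equation}\label{S1}
 c\,\sS^2\leq\sum_\pm\int_{\R^n_\pm}H^\pm\cdot\Lambda E^\pm\dd X+C\eta^2\sN^2+C\eps^2.
\end{equation}

\step{Step 3: Cancellation between the two sides}
Let $R_j=\Lambda^{-1}\partial_j$ be the Riesz transforms on $\R^d$. Put $TE:=-\sum_{j=1}^dR_jE_j$, where $E_j$ denotes the $j$-th column. For $0\leq i\leq d$,
\[
 \partial_i(TE)=\Lambda E_i-\sum_{j=1}^dR_j(\partial_iE_j-\partial_jE_i).
\]
Thus $\|\nabla(TE)-\Lambda E\|_{L^2(\R^n_\pm)}\lesssim\eps$ by \eqref{divcurl}. Integrating by parts and using \eqref{divcurl} again, we find
\[
 \int_{\R^n_\pm}H^\pm\cdot\Lambda E^\pm\dd X=\mp\int_{\{t=0\}}H^\pm_\pe\cdot TE^\pm\dd x+O(\eps\sN).
\]
On $\{t=0\}$, hypothesis (c) gives $\|E^+-E^-\|_2+\|H^+-H^-\|_2\lesssim\eps+\eta\sN$. The two boundary integrals have opposite signs, so their sum is $O((\eps+\eta\sN)\sN)$. Now \eqref{S1} becomes
\[
 \sS^2\lesssim\eta\sN^2+\eps\sN+\eps^2.
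\]
Moreover $\|f_0\|_2^2=\mp2\int_{\R^n_\pm}f\cdot\partial_tf\dd X$, and $|\int f\cdot D\tilde f\dd X|\lesssim\sS^2$ by Plancherel's theorem. From \eqref{evol} we conclude
\begin{equation}\label{trace}
 \|f_0^\pm\|_{L^2(\R^d)}^2\lesssim\sS^2+\eps\sN\lesssim\eta\sN^2+\eps\sN+\eps^2.
\end{equation}

\step{Step 4: The non-tangential estimate}
The field $z$ satisfies (b) on the whole half-space, with $3\eps$ in place of $\eps$. Indeed, $|z-Z|\leq\eps$ everywhere, and if one of the two points lies outside $\cC_4$, then the other one lies outside $\cC_1$.

We argue on $\R^n_+$, the other side being the same. Fix $(t,x)\in\cC_4^+$ with $t>0$ and put $z_\circ:=z(t,x)$. Let $0<s\leq t$ and $|y-x|\leq t$. Chaining gives $|z(s,y)-z_\circ|\lesssim\eps(1+\log\frac ts)$. By \eqref{b} and \eqref{divcurl},
\begin{equation}\label{box}
 |E(s,y)-z_\circ|+|H(s,y)-b(z_\circ)|\lesssim\eta|z_\circ|+\eps\big(1+\log\tfrac ts\big).
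\end{equation}
Since $D$ annihilates constants, $t|\Av_tD\tilde f_s(x)|$ obeys the same bound. We apply $\Av_t$ to \eqref{evol} and integrate over $0<s<t$. This gives
\[
 |\Av_tf_t(x)-\Av_tf_0(x)|\lesssim\eta|z_\circ|+\eps.
\]
Using \eqref{box} with $s=t$, we obtain $|b(z_\circ)_\pe|+|(z_\circ)_\pa|\lesssim|\Av_tf_0(x)|+\eta|z_\circ|+\eps$. On the other hand, \eqref{b} implies
\[
 |z_\circ|^2\lesssim b(z_\circ)\cdot z_\circ\lesssim|z_\circ|\big(|b(z_\circ)_\pe|+|(z_\circ)_\pa|\big).
\]
If $\eta$ is small, it follows that $|z(t,x)|\lesssim|\Av_tf_0(x)|+\eps$ on $\cC_4^+$. Outside this set $z$ vanishes. The Hardy--Littlewood maximal theorem and \eqref{trace} yield
\[
 \sN^2\lesssim\sum_\pm\|f_0^\pm\|_2^2+\eps^2\lesssim\eta\sN^2+\eps\sN+\eps^2.
\]
For sufficiently small $\eta$ this gives $\sN\lesssim\eps$, which contains the claim.
\end{proof}

\section{From oscillations to maximal functions}\label{sec:FS}

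\noindent In this section $\Gamma$ is uniformly rectifiable and $G$ is any field that is $p$-harmonic in $\R^n\setminus\Gamma$. We take $\eta$ from Proposition~\ref{prop:key}, put $K:=10^5/(c_0\eta)$, and fix a corona decomposition with this parameter. The \emph{Whitney region} of a cube $Q$ is
\[
 U_Q:=\{X\in B(P_Q,K\ell(Q));\ \delta(X)\geq\ell(Q)/K\}.
\]
It contains points on all sides of $\Gamma$. For a field $W$ we write
\[
 W_Q:=W(X_Q),\qquad\osc_QW:=\sup_{X,Y\in U_Q}|W(X)-W(Y)|.
\]
If $\widehat Q$ is the parent of $Q$, then $X_Q\in U_Q\cap U_{\widehat Q}$, so that
\begin{equation}\label{parent}
 |W_Q-W_{\widehat Q}|\leq\osc_{\widehat Q}W.
\end{equation}

\begin{theorem}\label{thm:FS}
Let $W=G$ or $W=a(G)$. Suppose there is a matrix $\zeta$ such that $W_Q\to\zeta$ along the ancestors of every cube. For $\tau\geq0$ put
\[
 W^*_\tau(P):=\sup_{Q\ni P,\ \ell(Q)>\tau}|W_Q-\zeta|,\qquad W^\sharp_\tau(P):=\sup_{Q\ni P,\ \ell(Q)>\tau}\osc_QW.
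\]
Then $\|W^*_\tau\|_{L^q(\sigma)}\lesssim\|W^\sharp_\tau\|_{L^q(\sigma)}$ for $0<q<\infty$, uniformly in $\tau$ and $\zeta$.
\end{theorem}

We prepare the proof with two lemmas. The first one moves Proposition~\ref{prop:key} to a tree.

\begin{lemma}\label{lem:tree}
Let $R$ belong to a tree $\cS$, and let $Q_1,\dots,Q_k\in\cS$ be disjoint subcubes of $R$. Let $\cT$ consist of all cubes $Q$ with $Q_j\subseteq Q\subseteq R$ for some $j$. Suppose $G_R\neq0$ and, for all $Q\in\cT$,
\[
 \sup_{U_Q}|G-G_R|\leq\tfrac12|G_R|,\qquad\osc_QG\leq\eps.
\]
Then $\sum_j|G_{Q_j}-G_R|^2\sigma(Q_j)\lesssim\eps^2\sigma(R)$.
\end{lemma}

\begin{proof}
After a similarity of $\R^n$ and multiplication of $G$ by a constant, we may assume that $|G_R|=1$, $P_R=0$, $\ell(R)=\frac14$, and $\Gamma_\cS=\{t=\varphi(x)\}$. Let $x_Q\in\R^d$ be the projection of $P_Q$, and put
\[
 \rho(x):=\min_{Q\in\cT}\big(\ell(Q)+|x-x_Q|\big),\qquad r(t,x):=|t|+\rho(x).
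\]
The function $\rho$ is $1$-Lipschitz and has a positive lower bound. Mollifying $\varphi\pm\frac\eta2\rho$, we obtain smooth $\eta$-Lipschitz functions $\varphi^\pm$ with $\frac\eta4\rho\leq\pm(\varphi^\pm-\varphi)\leq\eta\rho$. We say that $Q\in\cT$ \emph{fits} a point $(t,x)$ if, with $r=r(t,x)$,
\[
 r/100\leq\ell(Q)\leq100r\qquad\text{and}\qquad|x-x_Q|\leq100r.
\]

\step{Step 1: If $Q$ fits $(t,x)\in\cC_4^\pm$, then $X:=\Phi^\pm(t,x)\in U_Q$}
As $|\Av_t\varphi^\pm-\varphi^\pm|\leq\eta|t|$, the vertical distance from $X$ to $\Gamma_\cS$ lies between $\eta r/4$ and $2r$. Hence $\dist(X,\Gamma_\cS)\geq\eta r/8$ and $|X-P_Q|\leq103r\leq K\ell(Q)/2$. The points of $\Gamma$ in $B(P_Q,K\ell(Q))$ are within $\ell(Q)/K\leq\eta r/16$ of $\Gamma_\cS$. All other points of $\Gamma$ have distance at least $K\ell(Q)/2\geq r$ from $X$. Therefore $\delta(X)\geq\eta r/16\geq\ell(Q)/K$.

\step{Step 2: Proposition~\ref{prop:key} applies with $\xi=G_R$}
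Let $(t,x)\in\cC_4$, so that $r\leq9$. Start from a cube that realizes $\rho(x)$, and let $Q$ be the largest cube of $\cT$ that contains it and has $\ell(Q)\leq r$. Either $\ell(Q)>r/2$ or $Q=R$. In both cases $r/36\leq\ell(Q)\leq r$ and $|x-x_Q|\leq2r$, so $Q$ fits $(t,x)$. By Step~1 this gives (c) and the first half of (a).

If $(s,y)$ is as in (b), then $r/4\leq r(s,y)\leq2r$ and $|y-x_Q|\leq3r$. So $Q$ fits $(s,y)$ too, and (b) follows. On $\cC_4\setminus\cC_1$ we have $\frac34\leq r\leq9$, so that $R$ fits these points. This gives the second half of (a).

\step{Step 3: Conclusion}
We claim that the balls $B_j:=B(x_{Q_j},c_0\ell(Q_j)/4)\subseteq\{|x|\leq1\}$ are disjoint. Let $i\neq j$ with $\ell(Q_i)\leq\ell(Q_j)$, and put $\lambda:=|P_{Q_i}-P_{Q_j}|$. Then $c_0\ell(Q_j)\leq\lambda\leq\ell(R)$. The smallest cube $Q\supseteq Q_j$ with $\ell(Q)\geq\lambda$ belongs to $\cT$ and has $\ell(Q)\leq2\lambda/c_0$. So both points are within $\lambda/100$ of $\Gamma_\cS$. It follows that $|x_{Q_i}-x_{Q_j}|\geq\lambda/2$, which proves the claim.

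For $x\in B_j$ the cube $Q_j$ fits $(\ell(Q_j),x)$. Hence $|G_{Q_j}-G_R|\leq\eps+|Z^+(\ell(Q_j),x)|$. We square, integrate over $B_j$, and sum in $j$. Since $|B_j|\simeq\sigma(Q_j)$, Proposition~\ref{prop:key} completes the proof.
\end{proof}

The second lemma removes the non-degeneracy assumption and the restriction to one tree. Let $W$ be as in Theorem~\ref{thm:FS}.

\begin{lemma}\label{lem:local}
For every $\alpha>0$ there is $L_\alpha$, independent of $G$, with the following property. Let $R_0$ be a cube and $\lambda>0$. Let $\cF$ consist of those $Q\subseteq R_0$ for which $\osc_{Q'}W\leq\lambda$ whenever $Q\subseteq Q'\subseteq R_0$. Then the cubes $Q\in\cF$ with $|W_Q-W_{R_0}|>L_\alpha\lambda$ cover a set of measure at most $\alpha\sigma(R_0)$.
\end{lemma}

\begin{proof}
By homogeneity we may assume $\lambda=1$. If $R\in\cF$ belongs to a tree $\cS$, let $O(R,L)$ be the union of all $Q\in\cS\cap\cF$ with $Q\subseteq R$ and $|W_Q-W_R|>L$. We first prove
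\begin{equation}\label{ORL}
 \sigma(O(R,L))\lesssim L^{-2}\sigma(R).
\end{equation}

\step{Step 1: The non-degenerate case}
By \eqref{mono} there is $c_1\in(0,1)$ such that $|W-W_R|\leq2c_1|W_R|\neq0$ implies $|G-G_R|\leq\frac12|G_R|$. For any two points $X,Y$ where this holds,
\begin{equation}\label{compare}
 \frac{|G(X)-G(Y)|}{|G_R|}\simeq\frac{|W(X)-W(Y)|}{|W_R|}.
\end{equation}
Suppose $2\leq L\leq c_1|W_R|$. Take finitely many of the maximal cubes $Q_j$ in the definition of $O(R,L)$, and form $\cT$ as in Lemma~\ref{lem:tree}. By maximality and \eqref{parent}, $|W-W_R|\leq L+2\leq2L$ on $U_Q$ for each $Q\in\cT$. So Lemma~\ref{lem:tree} applies with $\eps\simeq|G_R|/|W_R|$. In view of \eqref{compare} it gives $L^2\sum_j\sigma(Q_j)\lesssim\sigma(R)$, and \eqref{ORL} follows.

\step{Step 2: The general case}
Put $L':=c_1L/4$. If $L'<2$, then \eqref{ORL} is trivial, so let $L'\geq2$. If $|W_R|\geq L/4$, we apply Step~1 with $L'$. Otherwise let $R_i$ be the maximal subcubes of $R$ in $\cS\cap\cF$ with $|W_{R_i}|\geq L/4$. By \eqref{parent}, $|W_{R_i}|\leq L/4+1$. Each cube $Q$ in the definition of $O(R,L)$ has $|W_Q|>3L/4$. So it lies in some $R_i$, and $|W_Q-W_{R_i}|>L'$. Thus $O(R,L)\subseteq\bigcup_iO(R_i,L')$, and Step~1 applies to each of the disjoint cubes $R_i$.

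\step{Step 3: Summing over the trees}
Call $R_0$, as well as all bad cubes and tops contained in it, \emph{marked}. The measures of the marked cubes add up to at most $C\sigma(R_0)$. Given $k\in\mathbb N$, discard the points that lie in more than $k$ marked cubes. Also discard $O(R,L)$ for every marked $R\in\cF$ that is not bad. By \eqref{ORL}, the discarded set has measure $\lesssim(k^{-1}+L^{-2})\sigma(R_0)$. This is at most $\alpha\sigma(R_0)$ if $k$ and $L$ are large.

Let $Q\in\cF$ contain a point that was not discarded. Cut the chain of cubes from $R_0$ down to $Q$ just before each marked cube. This gives at most $k$ pieces. An unmarked cube lies in the same tree as its parent. Hence each piece is either a single bad cube, or it starts with a marked cube and stays in one tree. The values of $W$ at the first and the last cube of a piece differ by at most $L$, and passing to the next piece costs at most $1$ by \eqref{parent}. So $|W_Q-W_{R_0}|\leq k(L+1)=:L_\alpha$.
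\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FS}]
Fix a cube $R$ with $\ell(R)>\tau$, and for $P\in R$ put
\[
 F_R(P):=\sup\{|W_Q-W_R|;\ P\in Q\subseteq R,\ \ell(Q)>\tau\}.
\]
Let $\alpha=2^{-q-1}$ and $\gamma=(1+L_\alpha)^{-1}$. For $\lambda>0$, the set $\{F_R>\lambda\}$ is the disjoint union of the maximal cubes $R_0\subseteq R$ with $\ell(R_0)>\tau$ and $|W_{R_0}-W_R|>\lambda$. Suppose $P\in R_0$ satisfies $F_R(P)>2\lambda$ and $W^\sharp_\tau(P)\leq\gamma\lambda$. By \eqref{parent}, $|W_{R_0}-W_R|\leq(1+\gamma)\lambda$. So $P$ lies in a cube $Q\subseteq R_0$ with $\ell(Q)>\tau$ and $|W_Q-W_{R_0}|>(1-\gamma)\lambda=L_\alpha\gamma\lambda$. Lemma~\ref{lem:local} at level $\gamma\lambda$ gives
\[
 \sigma\{F_R>2\lambda\}\leq2^{-q-1}\sigma\{F_R>\lambda\}+\sigma\big(R\cap\{W^\sharp_\tau>\gamma\lambda\}\big).
\]
We integrate against $\lambda^{q-1}\dd\lambda$ over $(0,\lambda_0)$, absorb the first term, which is finite since $\sigma(R)<\infty$, and let $\lambda_0\to\infty$. The result is $\|F_R\|_{L^q(R)}\lesssim\|W^\sharp_\tau\|_{L^q(R)}$.

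Now let $R$ run through the ancestors of a cube, and let $\Gamma'$ be their union. As $W_R\to\zeta$, Fatou's lemma gives $\|W^*_\tau\|_{L^q(\Gamma')}\lesssim\|W^\sharp_\tau\|_{L^q(\Gamma')}$. The sets $\Gamma'$ arising in this way form a countable partition of $\Gamma$, and we sum the $q$-th powers.
\end{proof}

\section{Estimates for layer potentials}\label{sec:layer}

\subsection{The single layer potential}\label{sub:single}

\begin{proof}[Proof of Theorem~\ref{thm:single}(i)]
Let $u$ be a potential, and put $W=a(\nabla u)$ and $\zeta=a(\xi)$. Fix $\max\{1,p'd/n\}<s<q$. By \eqref{F}, Lemma~\ref{lem:pot}, and Proposition~\ref{prop:excess}, each ball $B$ centered at $P\in\Gamma$ satisfies
\[
 e(W;\vartheta B)\leq\tfrac12e(W;B)+CM_sg(P).
\]
Since $e(W;B(P,r))\to0$ as $r\to\infty$, iteration gives $e(W;B(P,r))\lesssim M_sg(P)$ for all $r>0$.

Let $Q\ni P$ and $B=B(P,2K\ell(Q))$. For $X\in U_Q$, the ball $B(X,\ell(Q)/K)$ lies in $B\setminus\Gamma$. So \eqref{int1} shows
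\[
 \sup_{U_Q}|W-\langle W\rangle_B|+\|W-\langle W\rangle_B\|_{\kappa,B}\lesssim M_sg(P).
\]
It follows that $W^\sharp_0\lesssim M_sg$ and $\cM_\kappa(W-\zeta)\lesssim W^*_0+M_sg$. Also by \eqref{int1}, $|W_Q-\zeta|\lesssim\|W-\zeta\|_{\kappa,B}\to0$ as $\ell(Q)\to\infty$. Theorem~\ref{thm:FS} now yields
\begin{equation}\label{solid}
 \|\cM_\kappa(W-\zeta)\|_{L^q(\sigma)}\lesssim\|M_sg\|_{L^q(\sigma)}\lesssim\|g\|_{L^q(\sigma)},
\end{equation}
which implies \eqref{main}.

For existence, let $g_j\in\sG$ converge to $g$ in $L^q(\sigma)$. Let $W_j$ be the fluxes of the potentials from Lemma~\ref{lem:exist}. If $X\in B(P,r)\setminus\Gamma$, then the set $\Gamma\cap B(X,2\delta(X))\subseteq B(P,3r)$ has measure $\gtrsim\delta(X)^d$, and $N_*(W_j-\zeta)\geq|W_j(X)-\zeta|$ on it. Therefore $|W_j-\zeta|\lesssim I_{B(P,3r)}N_*(W_j-\zeta)$ on $B(P,r)$. Lemma~\ref{lem:pot} and \eqref{main} give
\[
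 \|W_j-\zeta\|_{p',B(P,r)}\lesssim r^{-d/q}\|g_j\|_{L^q(\sigma)}.
\]
By compactness we obtain a solution of \eqref{PL} with the same decay. It is a potential of $g$.
\end{proof}

\subsection{Necessity of uniform rectifiability}\label{sub:converse}
We use the theorem of Nazarov, Tolsa, and Volberg \cite{NTV}, proved in \cite{MMV} for $d=1$. It states that if $\mu$ is a $d$-Ahlfors regular measure in $\R^{1+d}$ and the truncated operators with kernel $(X-Y)/|X-Y|^{d+1}$ are uniformly bounded on $L^2(\mu)$, then the support of $\mu$ is uniformly rectifiable.

\begin{proof}[Proof of Theorem~\ref{thm:single}(ii)]
A scalar solution, completed by zeros, solves the system. So we may assume $m=1$. Let $|\xi|=1$. Then $a(\xi)=\xi$, and $A:=Da(\xi)=I+(p-2)\xi\otimes\xi$ is positive definite. Fix $g\in\sG$. For $0<\eps<1$ let $u_\eps$ be the potential of $\eps g$ from Lemma~\ref{lem:exist}, and put
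\[
 V_\eps:=\eps^{-1}(a(\nabla u_\eps)-\xi),\qquad Y_\eps:=\eps^{-1}(\nabla u_\eps-\xi).
\]
The right-hand side of \eqref{energy} is $O(\eps^2)$. Together with \eqref{mono} this gives
\[
 \sup_\eps\int_{\R^n}(1+\eps|V_\eps|)^{p'-2}|V_\eps|^2+(1+\eps|Y_\eps|)^{p-2}|Y_\eps|^2\dd X<\infty.
\]
In particular, $V_\eps$ is bounded in $L^\kappa_{\mathrm{loc}}$ and $Y_\eps$ is bounded in $L^{\min\{2,p\}}_{\mathrm{loc}}$.

By \eqref{int1}, along a sequence $\eps\to0$ we have $V_\eps\to V$ locally uniformly off $\Gamma$. Hence $Y_\eps\to Y:=A^{-1}V$ in the same sense. Both convergences also hold in distributions, and $Y\in L^2(\R^n)$ by Fatou's lemma. So $\curl Y=0$ and $-\dv AY=g\sigma$. This means $Y=\nabla\mathcal E_A*(g\sigma)$, where $\mathcal E_A$ is the fundamental solution of $-\dv A\nabla$. Passing to the limit in \eqref{main}, we find $\|N_*(Y)\|_{L^q(\sigma)}\lesssim\|g\|_{L^q(\sigma)}$.

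Let $T_rg(P):=\int_{|P-P'|>r}\nabla\mathcal E_A(P-P')g(P')\dd\sigma(P')$. If $X\in B(P,r)$ and $\delta(X)\geq c_0r$, then the size and smoothness of the kernel give $|T_rg(P)-Y(X)|\lesssim M_1g(P)$. Thus $|T_rg|\lesssim N_*(Y)+M_1g$. By density of $\sG$, the operators $T_r$ are uniformly bounded on $L^q(\sigma)$. Their kernels are antisymmetric, so the same holds on $L^{q'}(\sigma)$ and, by interpolation, on $L^2(\sigma)$.

The linear map $A^{-1/2}$ turns $T_r$ into a truncated Riesz transform, up to a constant invertible matrix and an error controlled by the maximal function. Therefore $A^{-1/2}\Gamma$ is uniformly rectifiable, and so is $\Gamma$.
\end{proof}

\subsection{The jump problem}\label{sub:jump}
Proposition~\ref{prop:excess} does not apply to fields with non-zero curl, but a softer estimate will do. For a solution of \eqref{FO} we put $k:=|g|^{1/(p-1)}+|h|$, and we fix $s$ with $\max\{1,p-1,pd/n\}<s<p$.

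\begin{lemma}\label{lem:flat}
For every $\eps>0$ there are $\vartheta_\eps\in(0,1)$ and $C_\eps$ with the following property. If $G\in L^p(B)$ solves \eqref{FO} in a ball $B$ centered at $P\in\Gamma$, then for some constant matrix $\xi$,
\[
 \|G-\xi\|_{p,\vartheta_\eps B}\leq\eps\|G\|_{p,B}+C_\eps M_sk(P).
\]
\end{lemma}

\begin{proof}
Put $\lambda:=M_sk(P)$, which we may assume finite, and $S:=\|G\|_{p,B}+\lambda$. By \eqref{F} and Lemma~\ref{lem:pot}, $\dv a(G)=\dv F$ with $\|F\|_{p',B}\lesssim\lambda^{p-1}$. The homotopy formula of Iwaniec and Lutoborski \cite[Sec.~4]{IL} writes a smooth field on a ball as a gradient plus a remainder, which is dominated by the Riesz potential of order one of the curl. Applying it to mollifications of $G$ and passing to the limit, we obtain $G=\nabla w+F'$ with $|F'|\lesssim I_Bh$. Thus $\|F'\|_{p,B}\lesssim\lambda$.

Let $v\in w+W^{1,p}_0(B)^m$ be $p$-harmonic. By minimality $\|\nabla v\|_{p,B}\lesssim S$. Testing with $w-v$ gives
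\begin{align*}
 \big\langle(a(G)-a(\nabla v))\cdot(G-\nabla v)\big\rangle_B
 &=\big\langle F\cdot\nabla(w-v)+(a(G)-a(\nabla v))\cdot F'\big\rangle_B\\
 &\lesssim\lambda^{p-1}S+\lambda S^{p-1}.
\end{align*}
By \eqref{mono}, for every $\gamma>0$,
\[
 |\xi-\xi'|^p\leq\gamma^p(|\xi|+|\xi'|)^p+C_\gamma(a(\xi)-a(\xi'))\cdot(\xi-\xi').
\]
With Young's inequality we conclude $\|G-\nabla v\|_{p,B}\lesssim\gamma S+C_\gamma\lambda$. Put $\xi=\nabla v(P)$. For $0<\varrho<\frac12$, \eqref{int2} yields
\[
 \|G-\xi\|_{p,\varrho B}\lesssim\varrho^\beta S+\varrho^{-n/p}(\gamma S+C_\gamma\lambda).
\]
It remains to choose first $\varrho=\vartheta_\eps$ and then $\gamma$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}]
For $\tau>0$ let $\cM^\tau(P):=\sup_{r>\tau}\|G\|_{p,B(P,r)}$. This function is bounded. Summing over dyadic radii gives $\int(\cM^\tau)^p\dd\sigma\lesssim\tau^{-1}\|G\|_{L^p(\R^n)}^p$. Hence $\cM^\tau\in L^q(\sigma)$.

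Let $Q\ni P$ with $\ell(Q)>\tau$, and let $B=B(P,2K\ell(Q))$. For $X\in U_Q$ and $0<\varrho<\frac12$ we compare $G(X)$ with the mean of $G$ on $B(X,\varrho\ell(Q)/K)$. By \eqref{int2}, for every constant $\xi$,
\[
 |G(X)-\xi|\lesssim\varrho^\beta\cM^\tau(P)+\varrho^{-n/p}\|G-\xi\|_{p,B}.
\]
Given $\eps>0$, we choose $\varrho$ small. Then we apply Lemma~\ref{lem:flat} with a small $\eps'$ to the ball $\vartheta_{\eps'}^{-1}B$. This provides $\xi$ with
\[
 \sup_{U_Q}|G-\xi|+\|G-\xi\|_{p,B}\leq\eps\cM^\tau(P)+C_\eps M_sk(P).
\]
Consequently, with $\zeta=0$,
\[
 G^\sharp_\tau\lesssim\eps\cM^\tau+C_\eps M_sk,\qquad\cM^\tau\lesssim G^*_\tau+\eps\cM^\tau+C_\eps M_sk.
\]
Since $G\in L^p(\R^n)$, \eqref{int2} shows that $G_Q\to0$ as $\ell(Q)\to\infty$. Theorem~\ref{thm:FS} gives $\|\cM^\tau\|_q\lesssim\eps\|\cM^\tau\|_q+C_\eps\|k\|_q$. We absorb the first term and let $\tau\to0$. As $N_*(G)\lesssim\cM_p(G)$, the proof is complete.
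\end{proof}

\section{Removable sets}\label{sec:removable}

\noindent We look for a density that vanishes wherever its own potential has a large gradient. We find it with Fan's theorem \cite{Fan}: if a set-valued map of a non-empty compact convex subset of a locally convex space into itself has a closed graph and non-empty convex values, then it has a fixed point.

\begin{proof}[Proof of Theorem~\ref{thm:denjoy}]
For (i) we may assume $\sigma(E)>0$. Split $E$ into Borel sets $E^+,E^-$ of equal measure. Let $\cK$ consist of all $g$ that vanish off $E$ and satisfy
\[
 0\leq\pm g\leq1\quad\text{on }E^\pm,\qquad\int_{E^\pm}g\dd\sigma=\pm\tfrac14\sigma(E).
\]
This is a convex subset of $\sG$. It is compact and metrizable in the weak topology of $L^2(\sigma)$.

For $g\in\cK$, Lemma~\ref{lem:exist} with $\xi=0$ provides a potential $u_g$, and $\nabla u_g$ is bounded in $L^p(\R^n)$ uniformly in $g$. Gradients of test functions are dense among the gradients in $L^p(\R^n)$. So, by strict monotonicity, $\nabla u_g$ is the only gradient in $L^p(\R^n)$ that solves \eqref{PL}. By compactness, $g_j\rightharpoonup g$ therefore implies $\nabla u_{g_j}\to\nabla u_g$ pointwise off $\Gamma$.

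The set $O_g:=\{P\in\Gamma;\ \cM_\kappa(a(\nabla u_g))(P)>L\}$ is relatively open in $\Gamma$. By \eqref{solid} with $q=p'$, we can fix $L\simeq1$ such that $\sigma(O_g)\leq\frac14\sigma(E)$ for all $g\in\cK$. Then the convex set
\[
 \cF(g):=\{h\in\cK;\ h=0\text{ a.e.\ on }O_g\}
\]
is non-empty.

To see that $\cF$ has a closed graph, let $g_j\rightharpoonup g$ and $h_j\rightharpoonup h$ with $h_j\in\cF(g_j)$. Every $P\in O_g$ has a neighborhood in $\Gamma$ that lies in $O_{g_j}$ for all large $j$. Otherwise there would be points $P_j\to P$ with $P_j\notin O_{g_j}$ along a subsequence, and Fatou's lemma would give $P\notin O_g$. So $h$ vanishes almost everywhere near each point of $O_g$, that is, $h\in\cF(g)$.

By Fan's theorem there is $g\in\cF(g)$. The support $\Sigma$ of $g\sigma$ does not meet $O_g$. Given $X\notin\Sigma$, let $P\in\Sigma$ be a nearest point and $r=|X-P|$. Since $u_g$ is $p$-harmonic in $B(X,r)$, \eqref{int1} gives
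\[
 |\nabla u_g(X)|^{p-1}\lesssim\|a(\nabla u_g)\|_{\kappa,B(P,2r)}\leq L.
\]
As $|\Sigma|=0$, this proves (i).

We turn to (ii). If $\mathcal H^d(E)>0$, then $E$ meets some rotated Lipschitz graph in a compact set of positive measure. Part (i) provides a Lipschitz function that is $p$-harmonic off $E$, but not in $\R^n$. Conversely, let $\mathcal H^d(E)=0$. Covering $E$ by small balls, we find smooth $0\leq\chi_j\leq1$, equal to $1$ near $E$, with $\chi_j\to0$ in $W^{1,1}(\R^n)$. Let $u$ be Lipschitz in $O$ and $p$-harmonic in $O\setminus E$. Testing with $(1-\chi_j)\phi$, $\phi\in C_c^\infty(O)$, and letting $j\to\infty$ shows that $u$ is $p$-harmonic in $O$.
\end{proof}

\section{Well-posedness}\label{sec:wp}

\noindent Here $m=1$ and $\Gamma=\partial\Omega$ for a bounded Lipschitz domain $\Omega$. Lemmas~\ref{lem:pot} and~\ref{lem:flat} remain valid, because their proofs only use the upper bound $\sigma(B(P,r))\lesssim r^d$. Constants depend on $p$ and on the Lipschitz character of $\Omega$.

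\begin{proof}[Proof of Theorem~\ref{thm:wp}]
First assume (i). Then $u\in W^{1,p}(\Omega)$. In a coordinate cylinder, the translates $u(t+\tau,x)$ converge to $u$ in $W^{1,p}$ as $\tau\downarrow0$. On the boundary their gradients are dominated by $N_*(\nabla u)$. Taking weak limits of their tangential and conormal derivatives, we obtain (ii) and (iii), with both boundary quantities bounded by $C\|N_*(\nabla u)\|_p$. It remains to prove the converse implications and the existence of limits.

\step{Step 1: Control by the full Cauchy data}
Suppose that (ii) and (iii) both hold. Then $G:=\mathbf 1_\Omega\nabla u$ solves \eqref{FO} in $\R^n$ with $h=-\nu\wedge\nabla_Tu$. The field $G$ vanishes on a fixed proportion of every ball $B$ centered at $P\in\partial\Omega$. So $\|G\|_{p,B}\lesssim\|G-\xi\|_{p,B}$ for all constants $\xi$. For small $\eps$, Lemma~\ref{lem:flat} therefore gives
\[
 \|G\|_{p,\vartheta_\eps B}\leq\tfrac12\|G\|_{p,B}+CM_sk(P).
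\]
Iterating from infinity, we find $\cM_p(G)\lesssim M_sk$. As $s<p$,
\begin{equation}\label{cauchy}
 \|\cM_p(G)\|_{L^p(\partial\Omega)}\lesssim\|g\|_{p'}^{1/(p-1)}+\|\nabla_Tu\|_p.
\end{equation}

\step{Step 2: The Rellich identity}
Suppose $u\in C^1(\overline\Omega)$. Let $V$ be a smooth vector field with $V\cdot\nu\geq1$ on $\partial\Omega$. Being a minimizer, $u$ is stationary under inner variations. This means that the tensor $|\nabla u|^pI-p\,\nabla u\otimes a(\nabla u)$ is divergence free. Hence
\[
 \bigg|\int_{\partial\Omega}|\nabla u|^p\,V\cdot\nu-p\,g\,V\cdot\nabla u\dd\sigma\bigg|\lesssim\mathsf E^p,\qquad\mathsf E:=\|\nabla u\|_{L^p(\Omega)}.
\]
On the boundary, $g\,V\cdot\nabla u=|\nabla u|^p\,V\cdot\nu+O(|\nabla u|^{p-1}|\nabla_Tu|)$. Since $p\neq1$, the quantity $\mathsf B:=\|\nabla u\|_{L^p(\partial\Omega)}$ satisfies both
\[
 \mathsf B^p\lesssim\|g\|_{p'}\mathsf B+\mathsf E^p\qquad\text{and}\qquad\mathsf B^p\lesssim\|\nabla_Tu\|_p\,\mathsf B^{p-1}+\mathsf E^p.
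\]
For every constant $c$ we have $\mathsf E^p=\int_{\partial\Omega}g(u-c)\dd\sigma$. This is at most $\mathsf B^{p-1}\|u-c\|_{L^p(\partial\Omega)}$. By the trace and Poincar\'e inequalities it is also $\lesssim\|g\|_{p'}\mathsf E$. Together with \eqref{cauchy} we obtain
\begin{equation}\label{apriori}
 \|\cM_p(\mathbf 1_\Omega\nabla u)\|_{L^p(\partial\Omega)}+\mathsf E\lesssim\min\Big\{\|g\|_{p'}^{1/(p-1)},\ \|u-c\|_{W^{1,p}(\partial\Omega)}\Big\}.
\end{equation}

\step{Step 3: Approximation}
We exhaust $\Omega$ by smooth domains $\Omega_j$ as in \cite[Thm.~1.12]{Ver}. In a fixed finite family of coordinate cylinders, $\partial\Omega_j$ is given by functions that converge uniformly to those describing $\partial\Omega$. Their gradients are uniformly bounded and converge almost everywhere. One field $V$ serves for all $j$, and the constant in \eqref{apriori} is uniform.

First let the Dirichlet or the Neumann datum of $u$ be the restriction of some $\phi\in C_c^\infty(\R^n)$. Let $u_j$ be the $p$-harmonic function in $\Omega_j$ with Dirichlet datum $\phi$, or with Neumann datum $\phi-c_j$, respectively. Here $c_j\to0$ is the mean of $\phi$ on $\partial\Omega_j$. These solutions are bounded. By Lieberman's theorem \cite{Lie}, bounded solutions with smooth data in a smooth domain are $C^1$ up to the boundary. So \eqref{apriori} applies to $u_j$.

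By compactness, a subsequence of $G_j:=\mathbf 1_{\Omega_j}\nabla u_j$ converges locally uniformly in $\Omega$ and weakly in $L^p$, and the fluxes converge weakly in $L^{p'}$. The limit is the gradient of a $p$-harmonic function with the same datum as $u$. In the Dirichlet case this is because $u_j-\phi\in W^{1,p}_0(\Omega)$, and in the Neumann case it follows by testing with smooth functions. By uniqueness, the limit is $G=\mathbf 1_\Omega\nabla u$. Fatou's lemma gives $\cM_p(G)(P)\leq\liminf_j\cM_p(G_j)(P_j)$ whenever $\partial\Omega_j\ni P_j\to P$. A second application, in the coordinate cylinders, shows that $u$ inherits the bound in \eqref{apriori} by the prescribed datum.

Restrictions of smooth functions are dense in $W^{1,p}(\partial\Omega)$ and in $L^{p'}(\partial\Omega)$. The same limiting argument in the fixed domain $\Omega$ extends the bound to all data. Since $N_*(\nabla u)\lesssim\cM_p(G)$, each of (ii) and (iii) implies (i) with the stated estimate.

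\step{Step 4: Non-tangential limits}
Almost every $P\in\partial\Omega$ has the following properties. First, $\cM_p(G)(P)<\infty$. Second, $\partial\Omega$ has a tangent plane at $P$, parallel to $\Pi=\{X\cdot\nu(P)=0\}$. Third, the blow-ups of $g\sigma$ and $h\sigma$ at $P$ converge weakly to $g(P)\mathcal H^d|_\Pi$ and $h(P)\mathcal H^d|_\Pi$. Fix such a point. The map $\lambda\mapsto a(\nabla_Tu(P)+\lambda\nu(P))\cdot\nu(P)$ is an increasing bijection of $\R$. So there is exactly one $\xi$ with tangential part $\nabla_Tu(P)$ and $a(\xi)\cdot\nu(P)=g(P)$.

Let $r_j\to0$. By compactness, a subsequence of $G(P+r_j\,\cdot)$ converges locally uniformly off $\Pi$ to a field $G_\infty$. It vanishes on $\{X\cdot\nu(P)>0\}$ and solves \eqref{FO} with the constant data $g(P)$ and $h(P)$ on $\Pi$. If we redefine $G_\infty$ to be $\xi$ on this half-space, then both jumps disappear. The resulting field is $p$-harmonic in $\R^n$, and its $L^p$-averages on the balls $B(0,r)$ are bounded. By \eqref{int2} it is constant, hence equal to $\xi$. As the sequence $r_j$ was arbitrary, $\nabla u$ has the non-tangential limit $\xi$ at $P$.
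\end{proof}

\end{document}
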